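\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{obstruction}[theorem]{Obstruction}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\calc}{\mathcal{C}}
\newcommand{\cala}{\mathcal{A}}
\newcommand{\calr}{\mathcal{R}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\lk}{\operatorname{lk}}

\begin{document}

\title[Torsion and the solvable filtration]{Torsion in the concordance group and the solvable filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Concordance, torsion, solvable filtration, von Neumann signatures.}
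\begin{abstract}
We show that if a knot $K$ with irreducible Alexander polynomial has finite concordance order, then $K\#K$ is rationally $(n)$-solvable for every $n$. More generally, consider the subgroup of the topological concordance group generated by all anisotropic knots whose Alexander polynomials have no cyclotomic factor. Modulo the intersection of the rational solvable filtration this subgroup is isomorphic to $\zz^\infty\oplus\zz_2^\infty$. The quotient thus has no elements of order four and no odd torsion.
\end{abstract}
\maketitle

\section{Introduction}

Let $\calc$ denote the topological concordance group. Its elements are oriented knots in $S^3$ modulo those which bound locally flat disks in $B^4$. Addition is connected sum, and the inverse $-K$ of $K$ is its reversed mirror image. Every known nontrivial torsion element of $\calc$, or of its smooth counterpart, has order two. Whether any other finite order occurs is a long-standing question.

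In this paper we answer the question for a large subgroup of $\calc$, up to an error which lies in every term of the rational solvable filtration of Cochran, Orr and Teichner \cite{COT}. We write $\calr_n\subset\calc$ for the subgroup of knots that are rationally $(n)$-solvable by means of a 4-manifold whose first homology is generated by a meridian (see section \ref{solutions}), and we put $\calr_\infty=\bigcap_n\calr_n$. Every $(n)$-solvable knot lies in $\calr_n$. On $\calr_\infty$ the Cochran--Orr--Teichner obstructions of all orders vanish.

A knot is {\sl anisotropic} if its rational Blanchfield form vanishes identically on no nonzero submodule. We call it {\sl admissible} if, in addition, no root of its Alexander polynomial is a root of unity. Let $\cala\subset\calc$ be the subgroup generated by the admissible knots.

\begin{theorem}\label{main}
Let $K\in\cala$, $m\ge1$ and $n\ge0$. If $mK\in\calr_{n+2}$, then $2K\in\calr_n$. If moreover $m$ is odd, then $K\in\calr_n$.

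In particular, if $K$ has finite concordance order, then $K\#K$ is rationally $(n)$-solvable for every $n$. If the order is odd, the same is true of $K$.
\end{theorem}

\begin{theorem}\label{structure}
The group $\cala/(\cala\cap\calr_\infty)$ is isomorphic to $\zz^\infty\oplus\zz_2^\infty$.
\end{theorem}

\begin{remark}
Admissibility is a condition on the Seifert form alone. A knot $K$ is anisotropic whenever $\Delta_K$ has no nonconstant factor $h(t)h(t^{-1})$, for instance when $\Delta_K$ is irreducible. If such a knot has finite order it is admissible, because a simple root on the unit circle forces a jump of the signature function.

The group $\cala$ also reaches arbitrarily deep into the solvable filtration. By \cite{CK}, for each $n\ge1$ it contains knots that are $(n)$-solvable and not $(n.5)$-solvable.
\end{remark}

We recall the earlier work on the problem. Levine \cite{Le} mapped $\calc$ onto the algebraic concordance group
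$$\zz^\infty\oplus\zz_2^\infty\oplus\zz_4^\infty .$$
The twist knots in $\cala$ already supply infinitely many independent elements of order four in this group. So theorem \ref{structure} has no analogue for Seifert forms, or for knots of high dimension. Livingston and Naik \cite{LN} used the invariants of Casson and Gordon \cite{CG} to show that many knots of algebraic order four have infinite order in $\calc$.

In the smooth category, Jabuka and Naik \cite{JN} used correction terms to exclude the order four for fourteen small knots. Their test treats one multiple of a knot at a time. Grigsby, Ruberman and Strle \cite{GRS} derived obstructions to all finite orders. The smooth orders of 2-bridge knots and of odd 3-stranded pretzel knots were determined by Lisca \cite{Li} and by Greene and Jabuka \cite{GJ}. Cochran, Harvey and Leidy \cite{CHL} found 2-torsion at all depths of the solvable filtration.

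Two lines of work are closer to ours. Miyazaki \cite{Mi} proved that if a sum of fibered knots with irreducible Alexander polynomials is ribbon, then its summands cancel in pairs. We obtain such a cancellation, modulo $\calr_\infty$, without assuming that the knots are fibered or that the disk is ribbon. S.-G.~Kim \cite{Ki} showed that Casson--Gordon invariants split along coprime Alexander polynomials, and splitting results for von Neumann invariants appear in \cite{KK,KKK}. In a torsion problem all summands have the same polynomial, so coprimality is of no help. Our splitting result, theorem \ref{splitting}, applies in that situation, and it produces the 4-manifolds themselves.

\begin{remark}
By theorem \ref{main}, a Cochran--Orr--Teichner obstruction of any order to the sliceness of $K\#K$ shows that $K\in\cala$ has infinite order. We do not settle the torsion problem itself. We do not prove that $K\#K$ is slice, or solvable in the integral sense. Our results say nothing about classes outside $\cala$, or about the smooth orders of topologically slice knots.
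\end{remark}

The main tool is a signature in which the regular representation of a solvable group is twisted by a Casson--Gordon character. By Fell's absorption principle, the twist has no effect on a summand of a connected sum if the character factors through the image of that summand's group. This isolates a single summand. We deduce that whenever one summand becomes abelian in a suitable solvable quotient, so do specific parts of the others. Relations of this kind provide the dual classes required for solvability.

Section \ref{background} reviews solutions and $\rho$-invariants. That material is standard, and our use of solvable groups with torsion follows Cha and Orr \cite{CO}. Section \ref{pairing} derives an obstruction which pairs off the Alexander modules of the summands of a solvable knot. Section \ref{construct} splits a solution along this pairing, and section \ref{applying} deduces theorems \ref{main} and \ref{structure}.

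\section{Solutions and von Neumann signatures}\label{background}

Manifolds are compact, oriented and topological. We write $G^{(n)}$ for the derived series of a group $G$, and we put $\Lambda=\qq[t^{\pm1}]$. The exterior of a knot $K$ is $E_K$, its zero-surgery is $M_K$, and $A_K=H_1(M_K;\Lambda)$ carries the Blanchfield form $\Bl$. We take $E_{-K}=-E_K$ with the same meridian, so that $A_{-K}$ is $A_K$ with the form negated. If $K$ is anisotropic, then $A_K=C\oplus C^\perp$ for every submodule $C$.

\subsection{Rational solutions}\label{solutions}
Let $U$ be a connected 4-manifold and $G$ a quotient of $\pi_1U$. A {\sl hyperbolic family} over $\qq G$ consists of classes $\ell_1,\dots,\ell_r,d_1,\dots,d_r\in H_2(U;\qq G)$, with $2r=b_2(U)$, whose equivariant intersection numbers satisfy
$$\ell_i\cdot\ell_j=0,\qquad \ell_i\cdot d_j=\delta_{ij}.$$
An {\sl $n$-solution} for $K$ is a connected 4-manifold $X$ with $\partial X=M_K$ such that $H_1(M_K;\zz)\to H_1(X;\zz)$ is an isomorphism and $X$ has a hyperbolic family over $\qq[\pi_1X/\pi_1X^{(n)}]$. This is \cite[Definition 4.1]{COT}, with the condition on $H_1$ strengthened from $\qq$ to $\zz$. Note that $X$ has Euler characteristic $2r$. We say that $K\in\calr_n$ if $K$ has an $n$-solution. The exterior of a slice disk is an $n$-solution for all $n$.

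Solutions can be glued. Since $M_{K\#P}=E_K\cup E_P$, an $n$-solution $X$ for $K\#P$ and an $n$-solution $X'$ for $-P\#K'$ give an $n$-solution
\begin{equation}\label{glue}
X\cup_{E_P}X'\quad\mbox{ for }\quad K\#K'.
\end{equation}
Indeed, the Mayer--Vietoris sequence shows that $H_1$ is $\zz$ and that $b_2$ is additive, and the two hyperbolic families together form a new one. It follows that $\calr_n$ is a subgroup of $\calc$.

Suppose that $X$ is an $n$-solution for $K=K_1\#\cdots\#K_m$, and abbreviate $M_i=M_{K_i}$ and $A_i=A_{K_i}$. Joining the products $M_i\times[0,1]$ along tubular neighborhoods of meridians gives the usual cobordism between $\bigsqcup M_i$ and $M_K$. Attaching it to $X$ yields a manifold $W$ with
$$\partial W=M_1\sqcup\dots\sqcup M_m,\qquad H_1(W;\zz)=\zz,\qquad H_1(W;\Lambda)=H_1(X;\Lambda).$$
We call $W$ the {\sl separated form} of $X$. Its Euler characteristic is $2r$ and its group is a quotient of $\pi_1X$. The meridians of the $K_i$ all represent one element $\mu\in\pi_1W$.

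We write $\eps$ for the epimorphism to $\zz$, and $W^k$, $M_i^k$ for the $k$-fold cyclic covers. These covers have their own epimorphisms to $\zz$, also denoted by $\eps$. Finally, let
$$\iota:A_1\oplus\dots\oplus A_m\longrightarrow H_1(W;\Lambda)$$
be induced by inclusion. For $n\ge1$ the kernel of $\iota$ is its own annihilator under $\Bl$ \cite[Theorem 4.4]{COT}.

\subsection{Twisted $\rho$-invariants}
Let $M$ be a closed connected 3-manifold, $\varphi:\pi_1M\to G$ a homomorphism and $\chi:\pi_1M\to U(1)$ a character. Twist the signature operator of $M$ by the flat line bundle of $\chi$ and lift it to the cover defined by $\ker\varphi$. Its von Neumann $\eta$-invariant, minus the ordinary $\eta$-invariant of $M$, is denoted by $\rho(M,\varphi,\chi)$. For trivial $\varphi$ this is the invariant $\rho(M,\chi)$ of \cite{APS}, and for trivial $\chi$ it is the invariant of \cite{ChG}. We use three properties.
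\begin{enumerate}
\item[(a)] If $\varphi$ and $\chi$ are defined on a 4-manifold $V$, then the sum of the $\rho$-invariants of its boundary components is, up to a universal sign, the $L^2$-signature of $V$ with coefficients in $\ell^2G\otimes\chi$ minus the ordinary signature of $V$.
\item[(b)] If $\chi$ is trivial on $\ker\varphi$, then $\rho(M,\varphi,\chi)=\rho(M,\varphi,1)$.
\item[(c)] If the image of $\varphi$ is abelian, then $\rho(M,\varphi,\chi)$ is the average of $\rho(M,\chi\psi)$ over all unitary characters $\psi$ of that image.
\end{enumerate}
Property (a) is the $L^2$-index theorem for manifolds with boundary \cite{Ram,LS}. It extends to topological $V$, since $V$ becomes smoothable after connected sum with a closed simply connected manifold \cite[Section 8.6]{FQ}. Property (b) is the absorption principle. It holds because the flat bundle lifts to a trivial one, and the $\eta$-invariant is computed from pointwise traces in the cover. Property (c) follows by Fourier transform.

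\subsection{Signatures of solutions}
A group is {\sl locally indicable} if each of its nontrivial finitely generated subgroups maps onto $\zz$. It is {\sl locally $p$-indicable} if each such subgroup maps onto $\zz/p$. We need the following facts.
\begin{itemize}
\item If $N$ is locally $p$-indicable, a map of free $\ff_pN$-modules is injective provided that it becomes injective after applying $\ff_p\otimes_{\ff_pN}-$ \cite{HS}.
\item If $G$ is solvable, a square matrix which is injective over $\mathbb CG$ is injective over $\ell^2G$ \cite[Theorem 6.37]{Lu}.
\item If $G$ is locally indicable and $\ff$ is a field, then $\ff G$ is a domain whose units are the nonzero multiples of group elements \cite{Hi}. If $G$ is also solvable, then $\ff G$ is an Ore domain.
\end{itemize}

\begin{lemma}\label{betti}
Let $V$ be a connected 4-manifold with nonempty boundary, and let $\pi_1V\to G\to\zz$ be epimorphisms whose composition is nontrivial on each boundary component. Suppose that $G$ is solvable and locally $p$-indicable, and that $H_1(V;\ff_p(t))=0$.

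Then for every character $\chi$ of $p$-power order, the $L^2$-Betti numbers of $V$ with coefficients in $\ell^2G\otimes\chi$ vanish outside degree $2$. If $G$ is locally indicable, the same holds for homology with coefficients in the skew field of fractions of $\qq G$ or of $\ff_pG$.
\end{lemma}

\begin{proof}
Degree $0$ is clear. Take a presentation of $\pi_1V$ with $e$ generators. Its Fox matrix has a square submatrix of size $e-1$ which is nonsingular over $\ff_p[t^{\pm1}]$. The first fact, applied to $\ker(G\to\zz)$, shows that this submatrix is injective over $\ff_pG$.

After twisting by $\chi$, the submatrix has entries in $\zz[\zeta]G$, where $\zeta\neq1$ is a root of unity of $p$-power order. Modulo $1-\zeta$ it is the matrix just considered. It is therefore injective over $\zz[\zeta]G$, hence over $\mathbb CG$, and hence over $\ell^2G$. Likewise, an injective square matrix over an Ore domain is invertible over the skew field of fractions. This settles degree $1$. Degrees $3$ and $4$ follow from Poincar\'e duality and the exact sequence of $(V,\partial V)$.
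\end{proof}

If $H_1(V;\zz)=\zz$, then $t-1$ acts surjectively on $H_1(V;\ff_p[t^{\pm1}])$, so this module is torsion. The homological hypothesis of the lemma then holds for $V$ and for all of its finite cyclic covers.

\begin{proposition}\label{vanishing}
Let $W$ be the separated form of an $n$-solution, $n\ge1$. Let $\varphi:\pi_1W^k\to G$ be an epimorphism onto a locally $p$-indicable group through which $\eps$ factors, and let $\chi$ be a character of $\pi_1W^k$ of $p$-power order. If both are trivial on $\pi_1W^{(n)}$, then
$$\sum_i\rho(M_i^k,\varphi,\chi)=\sum_i\rho(M_i^k,\varphi,1).$$
\end{proposition}

\begin{proof}
By lemma \ref{betti}, the second $L^2$-Betti number of $W^k$ equals its Euler characteristic $2rk$. The classes $\mu^c\ell_i$ and $\mu^cd_i$, $0\le c<k$, span a hyperbolic subspace of that dimension. So the $L^2$-signature is zero, both for $\chi$ and for the trivial character. Now use (a).
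\end{proof}

\section{The pairing obstruction}\label{pairing}

\subsection{Averaged Casson--Gordon invariants}
Let $K$ be an admissible knot of genus $g$, and put $M=M_K$. Then $H_1(M^k;\zz)=\zz\oplus T_k$, where $\zz$ is generated by $\mu^k$ and $T_k$ is the first homology of the $k$-fold branched cover. The group $T_k$ is finite and carries the nonsingular linking form $\lk$. We extend characters $\psi$ of $T_k$ trivially over $\zz$ and put
$$\bar\rho(\psi)=\rho(M^k,\eps,\psi)=\int_{S^1}\rho(M^k,\psi\omega^\eps)\,d\omega .$$
For $x\in T_k$ let $\psi_x=\exp(2\pi i\lk(x,\cdot))$. Modulo $\zz$ the integrand is given by the linking form, and congruences of that kind underlie \cite{LN}. Integration destroys the congruence, but Galois conjugation recovers what we need.

\begin{lemma}\label{galois}
There is a constant $c=c(K)$ with the following property. Let $p>c$ be prime, let $k\ge1$, and let $x,x'\in T_k$ have $p$-power order. If $\bar\rho(\psi_{ax})=\bar\rho(\psi_{ax'})$ for all $a$ prime to $p$, then $\lk(x,x)=\lk(x',x')$.
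\end{lemma}

\begin{proof}
Extend the line bundle of $\psi_x\omega^\eps$ over a 4-manifold bounded by $M^k$. The index theorem \cite{APS} for the twisted signature operator expresses $\rho$ modulo $\zz$ as $\pm2\int c_1^2$. Therefore
\begin{equation}\label{modz}
\rho(M^k,\psi_x\omega^\eps)\equiv\pm2\lk(x,x)\pmod\zz
\end{equation}
for all $\omega\in S^1$, with a universal sign.

Cut $M^k$ along a lift $\Sigma$ of a closed Seifert surface of genus $g$. The Mayer--Vietoris sequence computes $H_*(M^k;\psi_x\omega^\eps)$ from the kernel and cokernel of
$$i_+-\omega i_-:H_*(\Sigma;\psi_x)\longrightarrow H_*(M^k\setminus\Sigma;\psi_x).$$
We have $H_*(M^k;\ff_p(t))=0$. As $\psi_x$ has $p$-power order, the twisted homology then vanishes for generic $\omega$. So $i_+-\omega i_-$ is a square matrix of size at most $2g+2$. Its determinant $P_x(\omega)$ is a nonzero polynomial over the field generated by the values of $\psi_x$.

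Away from the roots of $P_x$ the function $\omega\mapsto\rho(M^k,\psi_x\omega^\eps)$ is continuous, hence locally constant by \eqref{modz}. At a root it jumps by an integer. The jump is at most twice the dimension of the kernel of the operator, and so at most $4g+4$, in absolute value.

Let $S(x)$ be the set of all products $\prod\omega_j^{n_j}$, where the $\omega_j$ are the nonzero complex roots of $P_x$ and $|n_j|\le4g+4$. It has at most $(8g+9)^{2g+2}$ elements. Integrating the step function gives
$$\exp(2\pi i\,\bar\rho(\psi_x))\in\exp(\pm4\pi i\lk(x,x))\cdot S(x).$$

Put $\theta=\exp\big(\pm4\pi i(\lk(x,x)-\lk(x',x'))\big)$. For $a$ prime to $p$, choose an automorphism $\sigma$ of $\overline\qq$ which raises all roots of unity of $p$-power order to the power $a$. Then $S(ax)=\sigma S(x)$ and $S(ax')=\sigma S(x')$. The hypothesis gives $\theta^{a^2}\in\sigma(S(x)S(x'))$, that is,
$$\theta^a\in S(x)S(x').$$
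If $\theta\ne1$, the left side takes at least $p-1$ values. This is impossible for $p>c=1+(8g+9)^{4g+4}$. Hence $\theta=1$, and the lemma follows because $p$ is odd.
\end{proof}

For a submodule $C\subset A_K$ let $C_p=C\cap H_1(M;\zz_{(p)}[t^{\pm1}])$. For all large $p$ the module $H_1(M;\zz_{(p)}[t^{\pm1}])$ is free of finite rank over $\zz_{(p)}$, and it is the orthogonal sum of $C_p$ and $(C^\perp)_p$. Given such a $p$, we always choose $k$ so that $t^k$ acts trivially on $H_1(M;\ff_p[t^{\pm1}])$. Put
$$T(C)=C_p/(t^k-1)C_p,\qquad\mbox{so that}\qquad T(C)/pT(C)=C_p/pC_p .$$
The linking form is induced by the Blanchfield form, so $T(C)$ is an orthogonal summand of $T_k$. We extend characters $y$ of $T(C)$ trivially over its complement, and expand
$$\bar\rho(y)=\sum_{\xi\in T(C)}\hat\rho(\xi)\,y(\xi).$$
A {\sl mode} is an element $\xi\ne0$ with $\hat\rho(\xi)\ne0$.

\begin{lemma}\label{modes}
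For all large $p$ the modes generate $T(C)$.
\end{lemma}

\begin{proof}
Otherwise there is a nonzero $x_0\in T(C)$ such that $\psi_{x_0}$ is trivial on all modes. Then $\bar\rho(\psi_{ax+ax_0})=\bar\rho(\psi_{ax})$ for all $a$ and all $x\in T(C)$. By lemma \ref{galois}, $2\lk(x,x_0)+\lk(x_0,x_0)=0$ for all such $x$. This contradicts nonsingularity.
\end{proof}

\subsection{Isolating one summand}
Let $W$ be the separated form of an $n$-solution for $K_1\#\cdots\#K_m$, where $n\ge2$. In this subsection only $K_1$ is assumed to be admissible.

\begin{lemma}\label{extend}
Let $C\subset A_1$ and $B_0\subset H_1(W;\Lambda)$ be submodules with $A_1\cap\iota^{-1}(B_0)=C^\perp$. For all large $p$, every character of $T(C)$ extends to a character of $\pi_1W^k$ of $p$-power order. The extension can be chosen to be trivial on $\mu^k$, and on each element of $\pi_1W^{(1)}$ whose class lies in $B_0$.
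\end{lemma}

\begin{proof}
Let $B'$ be the quotient of $H_1(W;\Lambda)/B_0$ by its cyclotomic primary components. Then $C$ embeds in $B'$. Let $B_p'\subset B'$ be the image of $H_1(W;\zz_{(p)}[t^{\pm1}])$. For large $p$, both $B'_p$ and $B'_p/C_p$ are free of finite rank over $\zz_{(p)}$.

No eigenvalue of $t$ on $B'$ is a root of unity. So $t^k-1$ is injective on $B'_p/C_p$, and $T(C)$ embeds in the finite $p$-group $B'_p/(t^k-1)B'_p$. Extend the character to that group, and pull it back by the homomorphism $\pi_1W\to B'_p\rtimes\zz$ which sends $\mu$ to $(0,1)$.
\end{proof}

\begin{proposition}\label{absorb}
Let $\Gamma$ be a locally indicable quotient of $\pi_1W$ through which $\eps$ factors, with $\Gamma^{(n)}=1$. Let $H_j\subset A_j$ be the submodule generated by the classes of the elements of $\ker(\pi_1M_j\to\Gamma)$. If the image of $\pi_1M_1$ in $\Gamma$ is cyclic, then
$$\iota(A_1)\subset\sum_{j\ne1}\iota(H_j).$$
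\end{proposition}

\begin{proof}
Let $B_0$ be the right side, and define $C$ by $C^\perp=A_1\cap\iota^{-1}(B_0)$. Take $p$ large. Extend a character $y$ of $T(C)$ to a character $\chi$ by lemma \ref{extend}, and let $\varphi$ be the restriction of $\pi_1W\to\Gamma$ to $\pi_1W^k$.

For $j\ne1$ the character $\chi$ is trivial on the kernel of $\varphi|\pi_1M_j^k$. By (b), all terms with $j\ne1$ cancel in proposition \ref{vanishing}. What remains is $\bar\rho(y)=\bar\rho(1)$. Since $y$ is arbitrary, there are no modes. Lemma \ref{modes} gives $T(C)=0$, and so $C=0$.
\end{proof}

\subsection{The obstruction}
When all summands are admissible, proposition \ref{absorb} determines the shape of $\ker\iota$.

\begin{obstruction}\label{obstruction}
Let $X$ be an $n$-solution, $n\ge2$, for a sum of admissible knots $K_1\#\cdots\#K_m$. For $i\ne j$ put $B_{ij}=A_i\cap\iota^{-1}\iota(A_j)$. Then $\iota$ is injective on each $A_i$, and there are orthogonal decompositions
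$$A_i=\bigoplus_{j\ne i}B_{ij}.$$
Define isomorphisms $u_{ij}:B_{ji}\to B_{ij}$ by $\iota u_{ij}=\iota$. Then $\ker\iota$ is the direct sum, over $i<j$, of the graphs $\{b-u_{ij}b\mid b\in B_{ji}\}$.
\end{obstruction}

\begin{proof}
Since $\ker\iota$ is isotropic and $A_i$ is anisotropic, $\iota$ is injective on $A_i$. Apply proposition \ref{absorb}, with $K_i$ in the role of $K_1$, to the image of $\pi_1W$ in
$$\big(H_1(W;\Lambda)/\iota(A_i)\big)\rtimes\zz .$$
Here $H_j\subset B_{ji}$, so $A_i=\sum_jB_{ij}$.

The graphs lie in $\ker\iota$. Pairing the graphs for $\{i,j\}$ and $\{i,s\}$ shows that $B_{ij}\perp B_{is}$ when $j\ne s$. By anisotropy the sum is direct. The graphs therefore span half of $\bigoplus A_i$, and so they span $\ker\iota$.
\end{proof}

We call the submodules $B_{ij}$ the {\sl strands} of $K_i$ in $X$.

\section{Splitting a solution}\label{construct}

\begin{theorem}\label{splitting}
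Let $X$ be an $(n+2)$-solution for a sum of admissible knots $K_1\#\cdots\#K_m$, where $n\ge0$. Let $J\subset\{1,\dots,m\}$, and suppose that $B_{ij}=0$ whenever $i\in J$ and $j\notin J$. Then $L=\#_{j\notin J}K_j$ lies in $\calr_n$.
\end{theorem}

The proof occupies this section. We cap off the summands indexed by $J$, compute the intersection form of the result, and then correct the fundamental group by surgery.

\subsection{Capping off}\label{capping}
Let $W$ be the separated form of $X$ with boundary components $M_L$ and $M_i$, $i\in J$. For $i\in J$ choose a 4-manifold $V_i$ of signature zero with $\partial V_i=-M_i$ and with $\pi_1V_i=\zz$ generated by the meridian. Such manifolds exist because $\Omega_3(S^1)=0$. Put
$$U=W\cup\bigcup_{i\in J}V_i .$$
Then $\partial U=M_L$, the group $H_1(U;\zz)=\zz$ is generated by $\mu$, and the Euler characteristic of $U$ is $b_2(U)=2r+\sum b_2(V_i)$.

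Until section \ref{surgery} we fix a locally indicable quotient $\Gamma$ of $\pi_1U$ through which $\eps$ factors and which satisfies $\Gamma^{(n+1)}=1$. Write $\Gamma=N\rtimes\langle\mu\rangle$ and $R=\qq\Gamma$, and let $D$ be the skew field of fractions of $R$. We identify $t$ with $\mu$, so that $R$ is a free $\Lambda$-module.

The module $F=\bigoplus_{i\in J}H_2(V_i;\Lambda)$ is free and its intersection form is nondegenerate. Its dual lattice is $F^*=\bigoplus H_2(V_i,\partial V_i;\Lambda)$. The discriminant form $F^*/F$ is $\bigoplus_{i\in J}A_i$ with the Blanchfield form, up to an overall sign which we ignore.

Boldface will denote extension of scalars from $\Lambda$ to $R$. Thus
$$\bA_i=H_1(M_i;R)=\bigoplus_{g\in N}g\otimes A_i,$$
and $\bA=\bigoplus_{i\in J}\bA_i=\bF^*/\bF$ has a nondegenerate form with values in $D/R$. Let
$$\bP=\ker\big(\bA\to H_1(W;R)\big),$$
and let $\bF_\bP\subset\bF^*$ be the preimage of $\bP$.

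\begin{lemma}\label{lift}
Every element of $\bF_\bP$ is the restriction of a class in $H_2(U;R)$ orthogonal to the hyperbolic family of $X$. Such classes have the same intersection numbers as their restrictions. In particular, $\bP$ is isotropic.

For all large $p$ the same statements hold with $\ff_p$ in place of $\qq$.
\end{lemma}

\begin{proof}
The sequence $H_2(U;R)\to H_2(U,W;R)=\bF^*\to H_1(W;R)$ is exact, so lifts exist. The classes $\ell_i,d_i$ lie in $W$ and span a unimodular form. Subtracting a combination of them makes a lift orthogonal to them.

By lemma \ref{betti}, $H_2(U;D)$ has dimension $2r+\sum b_2(V_i)$. It is therefore the orthogonal sum of $D\otimes\bF$ and the span of the $\ell_i,d_i$. Over $D$ our lifts lie in $D\otimes\bF$, where they coincide with their restrictions. This proves the second statement. Since intersection numbers in $U$ lie in $R$, the third follows.

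For large $p$ the hyperbolic family is defined over $\zz_{(p)}\Gamma$, and the argument applies to its reduction.
\end{proof}

\subsection{The kernel}
We next lift obstruction \ref{obstruction} from $\Lambda$ to $R$.

\begin{lemma}\label{graphs}
For distinct $i,j\in J$ there are $R$-isomorphisms $z_{ij}=z_{ji}^{-1}:\bB_{ji}\to\bB_{ij}$ such that $\bP$ is the sum of the graphs $\{b-z_{ij}b\}$. For all large $p$ these isomorphisms can be reduced modulo $p$, and the kernel with coefficients in $\ff_p\Gamma$ is the sum of the reduced graphs.
\end{lemma}

\begin{proof}
Fix $i\in J$ and let $\Pi=\ker(\pi_1W\to\Gamma)$, so that $H_1(W;R)=H_1(\Pi;\qq)$. Let $\Gamma'$ be the quotient of $\pi_1W$ by the kernel of
$$\Pi\longrightarrow H_1(W;R)/\operatorname{im}\bA_i .$$
It is an extension of $\Gamma$ by a torsion-free abelian group. So it is locally indicable, of derived length at most $n+2$. The image of $\pi_1M_i$ in $\Gamma'$ is cyclic, and proposition \ref{absorb} applies.

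For $j\in J\setminus\{i\}$, the submodule $H_j$ maps into $\operatorname{im}\bA_i$. Passing to $\Lambda$ coefficients shows that $H_j\subset B_{ji}$. On the other hand, the proposition gives
$$\iota(A_i)\subset\iota(A_L)+\sum_{j\in J\setminus\{i\}}\iota(H_j).$$
By obstruction \ref{obstruction} and the hypothesis on $J$, we have $\iota(A_L)\cap\iota(A_i)=0$ and $\iota(A_i)=\bigoplus_{j\in J\setminus\{i\}}\iota(B_{ji})$. Hence $H_j=B_{ji}$. Thus for every $b\in\bB_{ji}$ there is an element $z_{ij}b\in\bA_i$ with $b-z_{ij}b\in\bP$.

Letting $i$ vary, we see that $\bP$ projects onto each $\bA_j$. As $\bP$ is isotropic, $\bP\cap\bA_j=0$. So the maps $z_{ij}$ are well defined and $R$-linear. For $s\ne i,j$, pairing $b-z_{ij}b$ with the graph of $z_{si}$ shows that $z_{ij}b\perp\bB_{is}$. Therefore $z_{ij}$ takes values in $\bB_{ij}$, and $z_{ji}$ is its inverse.

Any element of $\bP$ can be changed by elements of the graphs so as to lie in $\bigoplus_{i<j}\bB_{ij}$. Being orthogonal to all the graphs, it is then zero.

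Finally, the strands, the maps $z_{ij}$ and null-homologies for generators of their graphs involve finitely many denominators. So for large $p$ the reduced graphs lie in the kernel over $\ff_p\Gamma$. That kernel is isotropic by lemma \ref{lift}, and the previous paragraph applies to it.
\end{proof}

\subsection{The form of the isomorphisms}
Fix distinct $i,j\in J$, and write $C=B_{ij}$, $C'=B_{ji}$, $u=u_{ij}$ and $z=z_{ij}$.

\begin{lemma}\label{monomial}
There is a decomposition of $\qq$-vector spaces $C=\bigoplus_{g\in N}C_g$ such that $z(u^{-1}x)=g\otimes x$ for $x\in C_g$. Moreover $tC_g=C_{\mu g\mu^{-1}}$.
\end{lemma}

\begin{proof}
Write $z(u^{-1}x)=\sum_gg\otimes e_g(x)$, with finitely many nonzero $\qq$-linear maps $e_g:C\to C$. Passing to $\Lambda$ coefficients gives $\sum e_g=1$. It suffices to show that the $e_g$ are mutually orthogonal idempotents. We then take $C_g=e_gC$, and the last assertion follows because $z$ commutes with $\mu$. It is enough to prove the required identities modulo every large prime $p$.

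Choose $k$ so that $t^k$ acts trivially on the mod $p$ Alexander modules of both $K_i$ and $K_j$. Then $u$ identifies $T(C')$ with $T(C)$. Apply lemma \ref{extend} to $C$, taking for $B_0$ the image of $A_L$ and of all strands other than $C$ and $C'$. Each character $y$ of $T(C)$ then extends to a character $\chi_y$ of $\pi_1W^k$. It restricts to $y\circ u$ on $M_j^k$, and it is trivial on the boundary components other than $M_i^k$ and $M_j^k$.

Let $\xi\in T(C)$ be a mode. Let $Z$ be the quotient of $H_1(W;\zz_{(p)}\Gamma)$ by the multiples of the integer $|T(C)|$, and by all $N$-translates of the images of the following two groups:
\begin{itemize}
\item the preimage of $\langle\xi\rangle$ under $H_1(M_i;\zz_{(p)}[t^{\pm1}])\to T(C)$;
\item the kernel of $H_1(M_j;\zz_{(p)}[t^{\pm1}])\to T(C')$.
\end{itemize}
Both groups are invariant under $t^k$. So the kernel of $\Pi\to Z$ is normal in $\pi_1W^k$. Let $\varphi:\pi_1W^k\to G$ be the corresponding quotient. The group $G$ is an extension of a subgroup of $\Gamma$ by an abelian $p$-group. It is locally $p$-indicable, and $\varphi$ kills $\pi_1W^{(n+2)}$.

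The images of $\pi_1M_i^k$ and $\pi_1M_j^k$ in $G$ are $\zz\times T(C)/H$ and $\zz\times T(C')/H'$, for subgroups $H$ and $H'$ with $\xi\in H$. By (c) and proposition \ref{vanishing}, the expression
$$\sum_{\eta\in H}\hat\rho_{K_i}(\eta)\,y(\eta)+\sum_{\eta\in H'}\hat\rho_{K_j}(\eta)\,y(u\eta)$$
does not depend on $y$. The coefficient of $y(\xi)$ must vanish, and therefore $u^{-1}\xi\in H'$.

Now reduce modulo $p$, and let $\bar\xi\in C_p/pC_p$ be the class of $\xi$. In $H_1(W;\ff_p\Gamma)$ the element $u^{-1}\bar\xi$ lies in the $\ff_pN$-span of $\bar\xi$ and of the strands of $K_i$ and $K_j$ other than $C$ and $C'$. By lemma \ref{graphs},
$$z(u^{-1}\bar\xi)\in\ff_pN\otimes\bar\xi .$$
By lemma \ref{modes}, the space $C_p/pC_p$ has a basis consisting of such elements $\bar\xi$. In this basis $zu^{-1}$ is an invertible diagonal matrix over $\ff_pN$. Its entries are units of augmentation $1$, so they are elements of $N$. Hence the $e_g$ are mutually orthogonal idempotents modulo $p$.
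\end{proof}

Only finitely many $C_g$ are nonzero, so the corresponding $g$ have finite orbits under conjugation by $\mu$. Let $b(g)$ be the length of the orbit of $g$, and put $\Lambda_g=\qq[t^{\pm b(g)}]$. Then $C_g$ is a $\Lambda_g$-module, and $\Lambda C_g=\Lambda\otimes_{\Lambda_g}C_g$.

\begin{lemma}\label{induced}
The submodules $\Lambda C_g$ belonging to distinct orbits are orthogonal. The form on $\Lambda C_g$ is induced from a form on $C_g$ which is the discriminant form of a nondegenerate hermitian $\Lambda_g$-lattice $G_g$.
\end{lemma}

\begin{proof}
Let $x\in C_g$ and $x'\in C_{g'}$. The map $u$ is an anti-isometry, so the isotropy of $\bP$ gives
$$\Bl(x,x')=g\,\Bl(x,x')\,g'^{-1}\quad\mbox{in }D/R.$$
Let $a$ be a common multiple of the orbit lengths, and let $q\in\qq[t^a]$ be a nonzero polynomial annihilating $C$. It commutes with $g$ and $g'$. Writing $\Bl(x,x')=q^{-1}\beta$ with $\beta\in\Lambda$, we obtain
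$$\beta-g\beta g'^{-1}\in qR .$$
This condition can be tested separately on each right coset of $\langle\mu^a\rangle$. Let $\beta_c$ be the part of $\beta$ with exponents congruent to $c$ modulo $a$. We find that $q$ divides $\beta_c$ unless $g=\mu^cg'\mu^{-c}$. So distinct orbits are orthogonal. For $g=g'$ we see that the form on $C_g$ takes values in $\qq(t^{b(g)})/\Lambda_g$.

This form is anisotropic, so it is an orthogonal sum of forms on simple modules $\Lambda_g/(f)$. Each $f$ is symmetric and has no root of unity among its roots. We may thus take $f$ to be a polynomial in $s=t^{b(g)}+t^{-b(g)}$. The value of the form on a generator is $h/f$, where $h\in\qq[s]$ is prime to $f$ and of smaller degree. The continued fraction expansion of $f/h$ in $\qq[s]$ gives a symmetric tridiagonal matrix presenting this form.
\end{proof}

\subsection{The intersection form}

\begin{proposition}\label{family}
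The connected sum of $U$ with sufficiently many copies of $S^2\times S^2$ has a hyperbolic family over $\qq\Gamma$.
\end{proposition}

\begin{proof}
By lemma \ref{lift} it suffices to show that $\bF_\bP$ becomes hyperbolic after adding a hyperbolic form. The number of classes is then correct, since $D\otimes\bF_\bP=D\otimes\bF$.

Consider the $\Lambda$-lattice
$$G=\bigoplus\Lambda\otimes_{\Lambda_g}(G_g\oplus-G_g),$$
with one summand for each pair $i<j$ in $J$ and each orbit in lemma \ref{induced}. We identify the discriminant forms of $G_g$ and $-G_g$ with $C_g$ and $u^{-1}C_g$. Then $G^*/G=F^*/F$, and $\bP$ defines an overlattice $\bG_\bP$ of $\bG$.

We claim that $\bG_\bP$ is hyperbolic. Put $Y=R\otimes_{\Lambda_g}G_g$. Since $g$ commutes with $\Lambda_g$, the map $r\otimes v\mapsto-rg\otimes v$ is an isometry of $Y$. By lemma \ref{monomial}, this isometry identifies the corresponding summand of $\bG_\bP$ with the overlattice
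$$\{(v,v')\in Y^*\oplus Y^*\mid v-v'\in Y\}$$
of $Y\oplus-Y$. That overlattice is the direct sum of the isotropic diagonal and of $Y\oplus0$, which is dual to the diagonal. This proves the claim.

We compare $\bF_\bP$ with $\bG_\bP$ by a standard device for lattices with the same discriminant form. The overlattice
$$E=\{(x,v)\in F^*\oplus G^*\mid [x]=[v]\}$$
of $F\oplus-G$ is unimodular. In $\mathbf E\oplus\bG_\bP$, the free submodule $I=\{(0,v;v)\mid v\in\bG\}$ is isotropic. It has duals, because $E\to G^*$ is onto. So it splits off a hyperbolic summand with complement $I^\perp/I$. The module $I^\perp$ consists of the elements of the form $(x,v;v)$, and projection to $x$ identifies $I^\perp/I$ with $\bF_\bP$. Hence $\bF_\bP$ and $\mathbf E$ agree up to hyperbolic summands.

Evaluation at $t=1$ is an isomorphism from the Witt group of unimodular hermitian forms over $\Lambda$ to the Witt group of $\qq$. This follows from the splitting theorem of \cite{Ran} and the vanishing of the odd $L$-groups of $\qq$. At $t=1$ the lattice $E$ becomes $F(1)\oplus-G(1)$. The second summand is hyperbolic by construction. The first is the ordinary intersection form of $\bigsqcup V_i$. It is unimodular over $\zz$ with signature zero, so it is hyperbolic over $\qq$. Thus $E$ is stably hyperbolic.
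\end{proof}

\subsection{Surgery}\label{surgery}
The definition of an $n$-solution involves a quotient of the fundamental group which need not be locally indicable. We deal with this by choosing $\Gamma$ suitably and applying a variant of Quillen's plus construction.

List the finite subsets $S_0,S_1,\dots$ of $\pi_1U$ so that each occurs infinitely often. Define quotients $Q_s$ of $Q_0=\pi_1U$ as follows. If $S_s$ generates a subgroup of $Q_s/Q_s^{(n+1)}$ with finite abelianization, let $Q_{s+1}$ be the quotient of $Q_s$ by the normal closure of $S_s$. Otherwise let $Q_{s+1}=Q_s$. Each $Q_s$ has abelianization $\zz$. Put
$$\Gamma=\varinjlim Q_s/Q_s^{(n+1)}.$$
If a finitely generated subgroup of $\Gamma$ has finite abelianization, then finitely many relations witness this. These hold at some finite stage, so the subgroup is killed at a later one. Hence $\Gamma$ is locally indicable.

Apply proposition \ref{family} to this $\Gamma$, and keep the name $U$ for the stabilized manifold. The cycles of a hyperbolic family and their intersection numbers involve finitely many group elements. So $U$ has a hyperbolic family over $\qq[Q_e/Q_e^{(n+1)}]$ for some $e$. It therefore has one over $\qq\Omega$, where $\Omega=Q_e/Q_e^{(n)}$.

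We construct manifolds $U=U_0,U_1,\dots,U_e$ with boundary $M_L$ and with $\pi_1U_s=Q_s$, each having a hyperbolic family over $\qq\Omega$. Suppose that $S_s=\{\gamma_1,\dots,\gamma_w\}$ is killed at stage $s<e$. Obtain $U_{s+1}$ by surgery on disjoint circles representing the $\gamma_i$. This increases $b_2$ by $2w$.

In $Q_s$, some positive power of $\gamma_i$ is a product of commutators of elements of $\langle S_s\rangle$ and commutators of elements of $Q_s^{(n)}$. Both of these subgroups map trivially to $\Omega$. So $\gamma_i$ lifts to a rationally null-homologous loop in the $\Omega$-cover. A rational null-homology of a push-off, together with the surgery disk, gives a class $d_i'$. These classes are dual to the belt spheres $\ell_i'$ of the surgeries, which are disjoint and have trivial normal bundles.

By general position the old hyperbolic family survives in $U_{s+1}$ and is orthogonal to the $\ell_i'$. Adding combinations of the $\ell'_i$ makes it orthogonal to the $d_i'$ as well, without changing its intersection numbers. Together with the $\ell_i'$ and $d_i'$ it forms a hyperbolic family for $U_{s+1}$.

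The manifold $U_e$ is an $n$-solution for $L$. This completes the proof of theorem \ref{splitting}. \qed

\section{Applying the obstruction}\label{applying}

A given slice disk for $mK$ need not satisfy the hypothesis of theorem \ref{splitting} for any useful set $J$, since the strands of one summand may lead to several others. We rearrange the strands by gluing.

Fix $n\ge2$. A {\sl relation} is a finite list of admissible knots together with an $n$-solution for their sum. Relations can be mirrored, and they can be glued along one or several summands by \eqref{glue}.

\subsection{Atoms}

\begin{lemma}\label{refine}
Let $K$ be a summand of two relations $X$ and $X'$, with strands $B_j$ in $X$ and $B'_l$ in $X'$. Then $A_K=\bigoplus_{j,l}(B_j\cap B'_l)$.
\end{lemma}

\begin{proof}
Glue $X$ to the mirror image of $X'$ along $K$. The kernel of $\iota$ for the new relation contains the graphs of $X$ and $X'$ which do not involve $K$. It also contains a copy of $A_K$, obtained by transporting each $x\in A_K$ along the strands to the summands on either side and taking the difference. These submodules are supported on complementary strands. Together they have half the total dimension, so they span the kernel.

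By obstruction \ref{obstruction} the kernel is spanned by elements supported on two summands. The same is then true of the copy of $A_K$. A nonzero $x\in A_K$ has support on both sides, so it is supported on two summands exactly when it lies in some $B_j\cap B_l'$.
\end{proof}

The orthogonal projections onto the strands of $K$, taken over all relations, therefore commute. So the strand decompositions of $A_K$ have a common refinement. We call its nonzero pieces the {\sl atoms} of $K$. Two distinct atoms of $K$ lie in different strands of some relation. An atom $\alpha$ of $K$ is also an atom of $-K$, and as such we denote it by $-\alpha$.

In any relation, the isomorphisms $u_{ij}$ carry atoms to atoms. To see this, let $\alpha\subset B_{ij}$ be an atom of $K_i$, and let $B'_l$ be the strands of $K_j$ in some other relation. Glue along $K_j$ as in lemma \ref{refine}. The submodules $u_{ij}(B_{ji}\cap B'_l)$ become strands of $K_i$, so $\alpha$ lies in one of them. Hence $u_{ji}\alpha$ lies in a single atom of $K_j$. By symmetry it equals that atom. Thus every relation {\sl matches} the atoms of its summands in pairs.

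Write $\alpha\sim\beta$ if some relation matches $\alpha$ with $-\beta$. The standard disk for $K\#-K$ shows that $\sim$ is reflexive. Mirroring shows that it is symmetric and compatible with negation, and gluing shows that it is transitive.

\begin{lemma}\label{reconnect}
Suppose that a relation matches atoms $\alpha$ and $\beta$ with atoms of two different summands $P$ and $P'$, neither of which contains $\alpha$ or $\beta$. If $\alpha\sim-\beta$, then there is a relation which retains all summands other than $P$ and $P'$, and all matches among them, and in which $\iota(\alpha)=\iota(\beta)$.

Consequently, no admissible knot has two distinct atoms $\alpha$ and $\beta$ with $\alpha\sim-\beta$.
\end{lemma}

\begin{proof}
Let $\alpha'$ and $\beta'$ be the atoms matched with $\alpha$ and $\beta$. Then $-\alpha'\sim\alpha\sim-\beta\sim\beta'$. So some relation with summands $-P$ and $-P'$ matches $-\alpha'$ with $-\beta'$. Glue it to the given one along $P\#P'$.

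If $\alpha$ and $\beta$ were distinct atoms of one knot, we could apply this to a relation in which they lie in different strands. The result would contradict the injectivity of $\iota$ on a single summand.
\end{proof}

\subsection{Counting atoms}
Let $\mathcal G_n$ be the abelian group generated by the equivalence classes of atoms, subject to $[\alpha]+[-\alpha]=0$. It is a direct sum of copies of $\zz$ and $\zz_2$, the latter arising from the classes with $\alpha\sim-\alpha$. For an admissible knot $K$, let $\nu_n(K)\in\mathcal G_n$ be the sum of the classes of its atoms.

\begin{proposition}\label{count}
For admissible knots $K_1,\dots,K_m$ and $n\ge2$,
$$\#_iK_i\in\calr_n\quad\Longrightarrow\quad\sum_i\nu_n(K_i)=0\quad\Longrightarrow\quad\#_iK_i\in\calr_{n-2}.$$
\end{proposition}

\begin{proof}
The first implication holds because a relation matches atoms in pairs.

For the second, consider relations having $K_1,\dots,K_m$ among their summands. One exists, since $\#_i(K_i\#-K_i)$ is slice. Choose one with as many matches as possible among the atoms of $K_1,\dots,K_m$.

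Suppose that one of these atoms, $\alpha$, is matched outside $K_1,\dots,K_m$. The atoms matched outside have sum zero in $\mathcal G_n$. So there is another one, $\beta$, with $\alpha\sim-\beta$. By the second part of lemma \ref{reconnect}, $\alpha$ and $\beta$ lie in different summands, and so do their partners. The first part then gives a relation with more matches, a contradiction.

Hence no nonzero strand joins $K_1,\dots,K_m$ to the remaining summands, and theorem \ref{splitting} applies.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Represent $K$ by a sum of admissible knots $K_i$, and put $v=\sum\nu_{n+2}(K_i)$. If $mK\in\calr_{n+2}$, then $mv=0$. All torsion in $\mathcal G_{n+2}$ has exponent two. So $2v=0$, and $v=0$ if $m$ is odd. Proposition \ref{count} gives $2K\in\calr_n$ in the first case and $K\in\calr_n$ in the second.
\end{proof}

\begin{proof}[Proof of theorem \ref{structure}]
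By proposition \ref{count}, the maps $\nu_n$ define an embedding
$$\cala/(\cala\cap\calr_\infty)\longrightarrow\prod_{n\ge2}\mathcal G_n\subset\prod\zz\times\prod\zz_2 .$$
An admissible knot $K$ has at most $\dim_\qq A_K$ atoms, whatever $n$ is. So the projection of the image to $\prod\zz$ is a countable group of bounded integer sequences. Every such group is free \cite{Sp}. Our quotient is therefore the direct sum of a free abelian group and a $\zz_2$-vector space, both countable.

It remains to see that both have infinite rank. Recall that knots in $\calr_\infty$ have metabolic rational Blanchfield forms. The twist knots with polynomials $at^2-(2a-1)t+a$, $a\ge2$, are admissible. Their signature functions jump at distinct points, so they are linearly independent in the quotient. The amphicheiral 2-bridge knots with polynomials $a^2t^2-(2a^2+1)t+a^2$, $a\ge1$, are admissible and have order two. These polynomials are distinct and irreducible, so the knots generate a copy of $\zz_2^\infty$ in the quotient.
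\end{proof}

\end{document}
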